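# A large deviation principle for the stochastic homogenization of fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a full large deviation principle, with speed $\varepsilon^{-d}$ and in the uniform topology, for the solution of a uniformly elliptic equation $F(D^2u^\varepsilon,x/\varepsilon,\omega)=f$ in an i.i.d. random medium. The dimension and the ellipticity ratio are arbitrary, and $F$ need not be convex. The rate function is the integral of an entropy density evaluated at the pointwise Hessian. We deduce exact logarithmic asymptotics for the probability of a macroscopic homogenization error.

## 1. Introduction

Fix $d\ge2$, a bounded Lipschitz domain $U\subset\mathbb R^d$, and functions $f\in C(\overline U)$ and $g\in C(\partial U)$. Let $u^\varepsilon$ be the viscosity solution of
$$F\Big(D^2u^\varepsilon,\frac x\varepsilon,\omega\Big)=f\ \text{ in }U,\qquad u^\varepsilon=g\ \text{ on }\partial U,\tag{1.1}$$
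where $F$ is a uniformly elliptic operator built locally from a family $\omega$ of i.i.d. random variables. This includes the generators of driftless diffusions in a random environment, as well as Bellman and Isaacs operators. As $\varepsilon\downarrow0$, the function $u^\varepsilon$ converges almost surely to the solution $\bar u$ of a deterministic equation. The purpose of this paper is to find the exact exponential rate of the probability that $u^\varepsilon$ is close to any other given function.

The almost sure convergence is due to Papanicolaou and Varadhan [PV] and Yurinskii [Yu] for linear equations, and to Caffarelli, Souganidis and Wang [CSW] in general. Caffarelli and Souganidis [CS] gave the first rate of convergence in the nonlinear case. Armstrong and Smart [AS1] then proved, for regular data, that for every $p<d$ there are $\alpha,C>0$ with
$$\mathbb P\big(\|u^\varepsilon-\bar u\|_\infty\ge C\varepsilon^\alpha\big)\le C\exp(-\varepsilon^{-p}).\tag{1.2}$$
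Further quantitative results can be found in [AL, GPT, AFL, HM]. Estimates of this kind bound the probability of a deviation from above, but do not identify its exponential rate. Bal, Ghanem and Langmore [BGL] obtained a large deviation principle (LDP) for a linear divergence-form equation in dimension one, where the solution is explicit. To our knowledge, no LDP was known for (1.1) when $d\ge2$, even for general linear $F$. There are related results at volume speed in first-passage percolation [BGS, Ve], where the cost of a deviation is also computed from small cubes in which the medium looks homogeneous.

The form of the answer is easy to guess. For $u^\varepsilon$ to resemble $u$, the medium near $x$ should imitate an ergodic medium whose homogenized operator takes the value $f(x)$ at $D^2u(x)$. The price is the relative entropy of that medium.

The difficulty lies in the lower bound. The functions $u$ that can occur are in general only Hölder continuous, so this prescription leads to an equation with merely measurable coefficients. Such equations may have several solutions, as Nadirashvili [Na] and Safonov [Saf] showed for linear equations in dimension $d\ge3$. A medium that imitates the right coefficients could therefore produce the wrong solution. Nor can one smooth $u$ by convolution, since the cost has no reason to be convex.

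We get around this by regularizing $u$ from one side at a time. This gives two equations with regular coefficients and nearly optimal cost. The first prevents solutions from falling below $u$, and the second prevents them from rising above $u$. A fixed point argument merges them into a single equation, which we then realize by a layered random medium.

The method uses the order structure of a single Dirichlet problem. We do not address the joint large deviations of solutions with different boundary data.

### 1.1. Main results

Let $\mu$ be a probability measure on a Polish space $\mathcal X$. Set $\Omega=\mathcal X^{\mathbb Z^d}$ and $\mathbb P=\mu^{\otimes\mathbb Z^d}$, and let $(\tau_z\omega)_k=\omega_{k+z}$. We write $\mathbb S^d$ for the symmetric $d\times d$ matrices, with operator norm $|\cdot|$.

We assume that $F:\mathbb S^d\times\mathbb R^d\times\Omega\to\mathbb R$ is measurable, and that there are $\Lambda\ge1$, $K>0$ and $R\in\mathbb N$ such that the following hold for all $M,y,y',\omega$.

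* **(F1)** $\operatorname{tr}N\le F(M+N,y,\omega)-F(M,y,\omega)\le\Lambda\operatorname{tr}N$ for every $N\ge0$.
* **(F2)** $|F(0,y,\omega)|+\|f\|_\infty\le K$ and $|F(M,y,\omega)-F(M,y',\omega)|\le K(1+|M|)|y-y'|$.
* **(F3)** $F(M,y+z,\omega)=F(M,y,\tau_z\omega)$ for $z\in\mathbb Z^d$, and $F(\cdot,y,\omega)$ depends only on the $\omega_z$ with $|z-y|_\infty\le R$.

Taking the lower ellipticity constant equal to $1$ is only a normalization. The regularity in $y$ ensures that (1.1) is well posed.

**Definition 1.1.** Random elements $X^\varepsilon$ of a metric space satisfy the LDP with speed $\varepsilon^{-d}$ and good rate function $J$ if $J$ takes values in $[0,\infty]$, the sets $\{J\le c\}$ are compact for $c<\infty$, and
$$\limsup_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P(X^\varepsilon\in A)\le-\inf_AJ,\qquad\liminf_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P(X^\varepsilon\in O)\ge-\inf_OJ$$
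for all closed sets $A$ and open sets $O$.

Let $\mathcal E$ be the set of shift-invariant ergodic probability measures on $\Omega$. Each $\mathbb Q\in\mathcal E$ has a homogenized operator $\overline F_{\mathbb Q}:\mathbb S^d\to\mathbb R$ and a specific relative entropy $h(\mathbb Q)$ with respect to $\mathbb P$. Both are recalled in Section 2.3. In particular, $\bar u$ solves $\overline F_{\mathbb P}(D^2\bar u)=f$ with boundary values $g$. For $M\in\mathbb S^d$ and $s\in\mathbb R$, define
$$I(M,s)=\lim_{\eta\downarrow0}\ \inf\big\{h(\mathbb Q):\ \mathbb Q\in\mathcal E,\ |\overline F_{\mathbb Q}(M)-s|\le\eta\big\},\tag{1.3}$$
with $\inf\emptyset=\infty$. The operators $\overline F_{\mathbb Q}$ are uniformly Lipschitz, so $I$ is lower semicontinuous.

We use the Pucci operators with constants $\Lambda^{-1}$ and $\Lambda$:
$$\mathcal P^+(M)=\Lambda\operatorname{tr}M_+-\Lambda^{-1}\operatorname{tr}M_-,\qquad\mathcal P^-(M)=-\mathcal P^+(-M).$$
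With inequalities understood in the viscosity sense, set
$$\mathcal S=\big\{u\in C(\overline U):\ u=g\text{ on }\partial U,\ \ \mathcal P^+(D^2u)\ge-K\text{ and }\mathcal P^-(D^2u)\le K\text{ in }U\big\}.$$
This is a compact subset of $C(\overline U)$ that contains every $u^\varepsilon$. Each $u\in\mathcal S$ is twice differentiable at almost every $x$, meaning that it has a second-order Taylor expansion there. We denote the corresponding Hessian by $D^2u(x)$, and define
$$J(u)=\begin{cases}\displaystyle\int_UI\big(D^2u(x),f(x)\big)\,dx&\text{if }u\in\mathcal S,\\ +\infty&\text{otherwise.}\end{cases}\tag{1.4}$$

**Theorem 1.2 (LDP for the solution).** *Under (F1)–(F3), the functions $u^\varepsilon$ satisfy the LDP in $(C(\overline U),\|\cdot\|_\infty)$ with speed $\varepsilon^{-d}$ and good rate function $J$.*

Thus, within $\mathcal S$, only the pointwise Hessian is charged. The behavior of $u$ on the null set where it has no Hessian carries no extra cost.

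**Proposition 1.3 (Zeros of the rate function).** *We have $I(M,s)=0$ if and only if $s=\overline F_{\mathbb P}(M)$, and $J(u)=0$ if and only if $u=\bar u$.*

For errors of fixed size, we can therefore replace (1.2) by exact logarithmic asymptotics at the endpoint $p=d$.

**Corollary 1.4 (Logarithmic asymptotics for the homogenization error).** *For $t>0$, let*
$$\kappa(t)=\inf\{J(u):\|u-\bar u\|_\infty\ge t\}.$$
*Then $\kappa(t)\in(0,\infty]$. At every continuity point $t$ of the nondecreasing function $\kappa$, hence for all but countably many $t$,*
$$\lim_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P\big(\|u^\varepsilon-\bar u\|_\infty\ge t\big)=-\kappa(t).$$
*Moreover, for each $x\in U$, the variables $u^\varepsilon(x)$ satisfy the LDP with speed $\varepsilon^{-d}$ and good rate function $a\mapsto\inf\{J(u):u(x)=a\}$, which vanishes only at $\bar u(x)$.*

When $F$ is linear, the last statement describes the large deviations, with respect to the environment, of quenched expectations for the associated diffusion. The choice $f=-1$, $g=0$ gives the mean exit time from $U$. The choice $f=0$ gives the integral of $g$ against the exit distribution.

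### 1.2. Large deviations for random checkerboards

Suppose that $\mathcal X$ is finite and that $\mu_*=\min_a\mu(\{a\})>0$. Let $F_a:\mathbb S^d\to\mathbb R$, $a\in\mathcal X$, satisfy (F1). Let $\zeta\ge0$ be a compactly supported Lipschitz function with $\sum_z\zeta(\cdot-z)=1$, and set
$$F(M,y,\omega)=\sum_{z\in\mathbb Z^d}\zeta(y-z)F_{\omega_z}(M).\tag{1.5}$$
Write $F_{\min}=\min_aF_a$ and $F_{\max}=\max_aF_a$. Let $u_{\min}$ and $u_{\max}$ solve the Dirichlet problem with data $f,g$ for these two operators. By comparison, $u_{\min}\le u^\varepsilon\le u_{\max}$ for every $\omega$.

**Theorem 1.5 (Domain of the rate function).** *For the medium (1.5), $J(u)$ is finite if and only if $u=g$ on $\partial U$ and, in the viscosity sense,*
$$F_{\min}(D^2u)\le f\le F_{\max}(D^2u)\quad\text{in }U.\tag{1.6}$$
*In that case $J(u)\le|U|\log(1/\mu_*)$. In particular, $0<\kappa(t)<\infty$ whenever*
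$$0<t\le\max\big(\|u_{\min}-\bar u\|_\infty,\|u_{\max}-\bar u\|_\infty\big).$$

For larger $t$, the event in Corollary 1.4 is empty.

### 1.3. Strategy of proof and plan of the paper

Section 2 collects the analytic and probabilistic tools. Section 3 proves the upper bound, first for quadratic polynomials and then for general functions by a covering argument. Section 4 contains the main step: every $u$ with $J(u)<\infty$ is close to the unique solution of an equation with regular coefficients whose cost is at most about $J(u)$. In Section 5 we realize such equations by a change of measure and finish the proof of Theorem 1.2. The remaining statements are proved in Section 6.

The hypotheses are invariant under replacing $F(M,y,\omega),f,g,u$ by $-F(-M,y,\omega),-f,-g,-u$. This exchanges subsolutions and supersolutions, and it is what we mean by "symmetry" below.

## 2. Preliminaries

### 2.1. Basic results on viscosity solutions

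Write $q_M(x)=\frac12x\cdot Mx$. We call $X\in\mathbb S^d$ a *super-Hessian* of $w$ at $x$ if, for some $p\in\mathbb R^d$,
$$w(x+\xi)\le w(x)+p\cdot\xi+q_X(\xi)+o(|\xi|^2).$$
A continuous function $w$ satisfies $H(D^2w,x)\ge0$, or is a *subsolution*, if $H(X,x)\ge0$ for every $x$ and every super-Hessian $X$ at $x$. Supersolutions are defined symmetrically. At a point where $w$ is twice differentiable, its super-Hessians are the matrices $X\ge D^2w(x)$.

Call a continuous operator $H$ *admissible* if
$$\mathcal P^-(M-N)\le H(M,x)-H(N,x)\le\mathcal P^+(M-N)$$
and
$$|H(M,x)-H(M,x')|\le C(1+|M|)|x-x'|+\varpi(|x-x'|)$$
for some constant $C$ and some modulus of continuity $\varpi$. We use the following standard facts.

* **(V1)** An admissible operator obeys the comparison principle in bounded open sets. In a bounded Lipschitz domain, its Dirichlet problem with continuous boundary data has a unique solution. Subsolutions and supersolutions are stable under locally uniform convergence of the functions and the operators. See [IL, CIL, CKLS].
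* **(V2)** For any bounded Lipschitz domain, any continuous boundary data and any constant $K$, the corresponding set $\mathcal S$ is compact in the uniform norm. See [CC, Chapter 4] and [CKLS].
* **(V3)** The elements of $\mathcal S$ are twice differentiable almost everywhere. See [CC, Chapter 7] and [CCKS, Section 3].

By (V1) and (V2), the solution of the Dirichlet problem depends continuously on the operator. This gives the measurability of all the solutions considered below.

If $w_1,w_2$ solve the same admissible equation, then
$$\mathcal P^+\big(D^2(w_1-w_2)\big)\ge0.\tag{2.1}$$
Otherwise $w_1-w_2-\phi$ would have a strict local maximum for some quadratic polynomial $\phi$ with $\mathcal P^+(D^2\phi)<0$. Since $w_2+\phi$ is a supersolution, this would contradict comparison in a small ball.

### 2.2. Two measure estimates

We need the Aleksandrov–Bakelman–Pucci estimate with a measurable right-hand side.

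**Lemma 2.1.** *Let $V$ be bounded and open, let $w\in C(\overline V)$, and let $e:V\to[0,\infty)$ be bounded and measurable. Suppose that $\mathcal P^+(X)\ge-e(x)$ for every $x\in V$ and every super-Hessian $X$ of $w$ at $x$. Then*
$$\max_{\overline V}w\le\max_{\partial V}w+C(d,\Lambda)\operatorname{diam}(V)\,\|e\|_{L^d(V)}.$$

*Proof.* Extend $\tilde w=(w-\max_{\partial V}w)_+$ by zero, and assume that $\tilde w\not\equiv0$. Then $\mathcal P^+(D^2\tilde w)\ge-\sup e$ in $\mathbb R^d$. Let $B\supset\overline V$ be a ball of radius $2\operatorname{diam}V$, and let $\Gamma$ be the concave envelope of $\tilde w$ in the concentric ball of twice the radius. By [CC, Lemmas 3.3 and 3.5], $\Gamma$ is $C^{1,1}$ in $B$ and
$$\max\tilde w\le C\operatorname{diam}(V)\Big(\int_{B\cap\{\Gamma=\tilde w\}}|\det D^2\Gamma|\Big)^{1/d}.$$
Since $\Gamma>0$ in $B$, the contact set lies in $\{\tilde w>0\}\subset V$. At almost every contact point, $D^2\Gamma\le0$ is a super-Hessian of $w$. There we have $\operatorname{tr}(-D^2\Gamma)\le\Lambda e$, and so $|\det D^2\Gamma|\le(\Lambda e/d)^d$. ∎

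For $u\in\mathcal S$ and $0<\delta\le1$, consider the sup-convolution
$$u^{[\delta]}(x)=\max_{y\in\overline U}\Big(u(y)-\frac{|x-y|^2}{2\delta}\Big),\qquad x\in\mathbb R^d.$$
The function $\Phi=\frac12|x|^2+\delta u^{[\delta]}$ is convex, hence twice differentiable almost everywhere. At such points the maximizer is unique and equals $T_\delta(x):=D\Phi(x)$. For $x\in\overline U$, any maximizer $y$ satisfies $|x-y|^2\le4\delta\|u\|_\infty$. In particular, $u^{[\delta]}\to u$ uniformly on $\overline U$.

The first part of the next lemma is a version of the sliding paraboloid estimate of Cabré [Cab] and Savin [Sav].

**Lemma 2.2.** *Let $u\in\mathcal S$ and let $U'\Subset U$ be open. Take $\delta$ small enough that $T_\delta$ maps $U'$ into $U$, and set $c_0=\Lambda(d\Lambda+K)$.*

1. *For every Borel set $A\subset U$, we have $|U'\cap T_\delta^{-1}(A)|\le c_0^d|A|$.*
2. *For almost every $x\in U'$, the function $u$ is twice differentiable at $T_\delta(x)$, and $D^2u^{[\delta]}(x)\ge D^2u(T_\delta(x))$.*
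3. *For every $\varphi\in L^1(U)$, we have $\varphi\circ T_\delta\to\varphi$ in $L^1(U')$ as $\delta\downarrow0$.*

*Proof.* Let $\Phi$ be twice differentiable at $x\in U'$, and put $y=T_\delta(x)$ and $\Psi=\frac12|\cdot|^2-\delta u$. By the definition of $\Phi$,
$$\Psi(y+\xi)\ge(x+\xi')\cdot(y+\xi)-\Phi(x+\xi')$$
for small $\xi$ and all $\xi'$, with equality at $\xi=\xi'=0$. Let $\sigma>0$, set $N=(D^2\Phi(x)+\sigma\,\mathrm{Id})^{-1}$, and choose $\xi'=N\xi$. Expanding $\Phi$ gives
$$\Psi(y+\xi)\ge\Psi(y)+x\cdot\xi+q_N(\xi)+o(|\xi|^2).$$
Thus $\delta^{-1}(\mathrm{Id}-N)$ is a super-Hessian of $u$ at $y$. Since $u\in\mathcal S$,
$$-K\delta\le\mathcal P^+(\mathrm{Id}-N)\le d\Lambda-\Lambda^{-1}\operatorname{tr}N.$$
Hence $\operatorname{tr}N\le c_0$, and letting $\sigma\downarrow0$ gives $D^2\Phi(x)\ge c_0^{-1}\mathrm{Id}$.

The absolutely continuous part of the Monge–Ampère measure $S\mapsto|\partial\Phi(S)|$ has density $\det D^2\Phi$ (see [Mc, Section 4]). Let $S$ be the set of points of $U'$ at which $\Phi$ is twice differentiable and $T_\delta\in A$. Then
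$$c_0^{-d}|S|\le\int_S\det D^2\Phi\le|\partial\Phi(S)|\le|A|,$$
which proves 1.

The differentiability statement in 2 follows from 1 and (V3). The matrix inequality follows from
$$u^{[\delta]}(x+\xi)\ge u(y+\xi)-\frac{|x-y|^2}{2\delta},$$
which is an equality at $\xi=0$.

Finally, 3 holds for uniformly continuous $\varphi$. It extends by density, because by 1 the maps $\varphi\mapsto\varphi\circ T_\delta$ from $L^1(U)$ to $L^1(U')$ have norm at most $c_0^d$. ∎

### 2.3. Homogenization and entropy

Let $G:\mathbb S^d\to\mathbb R$ satisfy (F1). We say that $\omega$ *homogenizes to $G$* if the following holds in every open set $V$. Whenever $\varepsilon_k\to0$, $F(D^2w_k,x/\varepsilon_k,\omega)=\varphi_k$ in $V$, and the continuous functions $w_k,\varphi_k$ converge locally uniformly to $w,\varphi$, we have $G(D^2w)=\varphi$ in $V$.

**Theorem 2.3 ([CSW]; see also [AS1, Section 1.2] and [AS2]).** *For every $\mathbb Q\in\mathcal E$, there is an operator $\overline F_{\mathbb Q}$ satisfying (F1) such that $\mathbb Q$-almost every $\omega$ homogenizes to $\overline F_{\mathbb Q}$. Moreover,*
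$$\inf_{y,\omega}F(M,y,\omega)\le\overline F_{\mathbb Q}(M)\le\sup_{y,\omega}F(M,y,\omega).\tag{2.2}$$

The references treat media that are stationary and ergodic under all translations of $\mathbb R^d$. They give almost sure convergence for all Dirichlet problems in smooth domains simultaneously. The local form above follows by comparison in balls. To cover lattice-stationary media, translate the medium by an independent uniform point of $[0,1)^d$, and note that homogenizing to $G$ is unaffected by a fixed translation.

Let $\operatorname{Ent}(\mathbb Q)$ be the relative entropy of $\mathbb Q$ with respect to $\mathbb P$, and let $\operatorname{Ent}_\Delta(\mathbb Q)$ be that of their marginals on $\Delta\subset\mathbb Z^d$. Since $\mathbb P$ is a product measure, $\operatorname{Ent}_\Delta$ is superadditive over disjoint sets. For shift-invariant $\mathbb Q$, it follows (see [Ge, Chapter 15]) that
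$$h(\mathbb Q)=\lim_{N\to\infty}N^{-d}\operatorname{Ent}_{\{1,\dots,N\}^d}(\mathbb Q)$$
exists, and that for every rectangular box $\Delta\subset\mathbb Z^d$,
$$\operatorname{Ent}_\Delta(\mathbb Q)\le h(\mathbb Q)\,\#\Delta.\tag{2.3}$$
We also use the standard inequality, valid for every probability measure $\mathbb Q$ and event $A$,
$$\mathbb Q(A)\log\frac1{\mathbb P(A)}\le\operatorname{Ent}(\mathbb Q)+\log2.\tag{2.4}$$

## 3. The large deviation upper bound

The goal of this section is the following local estimate.

**Proposition 3.1 (Local upper bound).** *For every $u\in C(\overline U)$,*
$$\lim_{r\downarrow0}\limsup_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P\big(\|u^\varepsilon-u\|_\infty<r\big)\le-J(u).$$

### 3.1. Estimates for good cubes

A *lattice cube* is a set $\square=z+[0,n]^d$ with $z\in\mathbb Z^d$ and $n\ge1$ an integer. Given $M$ and $s$, let $w_\square$ solve $F(D^2w_\square,y,\omega)=s$ in the interior of $\square$, with $w_\square=q_M$ on $\partial\square$. We call $\square$ *$(M,s,\delta)$-good* if
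$$|w_\square-q_M|\le\delta n^2\quad\text{on }\square.$$
This event depends only on the coordinates of $\omega$ in $z+\{-R,\dots,n+R\}^d$. Since $q_M(z+\cdot)-q_M$ is affine, it holds for $\omega$ exactly when $[0,n]^d$ is good for $\tau_z\omega$.

The next lemma is deterministic. Its use of Lemma 2.1 on a small contact set follows the obstacle method of [CSW].

**Lemma 3.2.** *Given $M$, $s$ and $\eta>0$, there is $\delta\in(0,1)$ with the following property. Suppose that $\omega$ homogenizes to $G$. Suppose also that, for infinitely many integers $k$, the cube $[-k,k]^d$ contains $(M,s,\delta)$-good cubes with disjoint interiors that fill at least a fraction $1-\delta$ of its volume. Then $|G(M)-s|\le\eta$.*

*Proof.* By symmetry, it is enough to bound $\beta=s-G(M)$ from above. We may assume that $\beta>0$.

Let $\phi(x)=\prod_i\sin(\pi x_i)$ on $[0,1]^d$, and fix one of the integers $k$. On each of the given cubes $\square=z+[0,n]^d$, define
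$$\tilde w_\square(y)=w_\square(y)+n^2\Big(\sqrt\delta\,\phi\Big(\frac{y-z}n\Big)-\delta\Big),\qquad W=\max(q_M,\tilde w_\square).$$
Set $W=q_M$ on the rest of $[-k,k]^d$. Since $\tilde w_\square<q_M$ on $\partial\square$, the function $W$ is continuous. Since $\square$ is good, $\tilde w_\square(y)>q_M(y)$ whenever $\phi((y-z)/n)>2\sqrt\delta$. Therefore
$$|\{W=q_M\}|\le\delta'(2k)^d,\qquad\text{where }\delta'=\delta+|\{\phi\le2\sqrt\delta\}|.$$
Note that $\delta'\to0$ as $\delta\downarrow0$.

Let $v_k$ solve $F(D^2v_k,y,\omega)=s$ in $(-k,k)^d$ with boundary values $q_M$. Let $X$ be a super-Hessian of $W-v_k$ at a point $y$. There are two cases.

* If $W(y)=q_M(y)$, then $X$ is a super-Hessian of $q_M-v_k$. Hence $F(M-X,y,\omega)\le s$, and $\mathcal P^+(X)\ge F(M,y,\omega)-s\ge-A$, where $A=K+d\Lambda|M|+|s|$.
* If $W(y)>q_M(y)$, then $y$ is interior to a good cube and $X$ is a super-Hessian of $\tilde w_\square-v_k$. By (2.1), $\mathcal P^+(X)\ge-C\sqrt\delta$.

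Here and below, $C$ depends only on $d$ and $\Lambda$. Lemma 2.1 gives
$$q_M-v_k\le W-v_k\le Ck^2\big(\sqrt\delta+A(\delta')^{1/d}\big).$$
By (V2), the functions $k^{-2}v_k(k\,\cdot)$ converge uniformly along a subsequence. The limit $v$ solves $G(D^2v)=s$ in $(-1,1)^d$ with boundary values $q_M$, and
$$-v(0)\le C\big(\sqrt\delta+A(\delta')^{1/d}\big).$$

On the other hand, $q_M$ is a supersolution of this equation, so $v\le q_M$. The function $q_M-\frac\beta{2d\Lambda}(1-|x|^2)$ is also a supersolution, and comparison in the unit ball gives $v(0)\le-\beta/(2d\Lambda)$. Hence $\beta\le\eta$ once $\delta$ is small enough, independently of $\omega$ and $G$. ∎

We now apply this to a medium made of independent conditioned blocks, a construction familiar from the study of specific entropy [Ge].

**Lemma 3.3.** *If $b<I(M,s)$, there is $\delta>0$ such that, for all large $n$,*
$$\mathbb P\big([0,n]^d\text{ is }(M,s,\delta)\text{-good}\big)\le e^{-bn^d}.$$

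*Proof.* We may assume that $b>0$. Choose $\eta>0$ such that $h(\mathbb Q)\ge b$ for every $\mathbb Q\in\mathcal E$ with $|\overline F_{\mathbb Q}(M)-s|\le\eta$. Take $\delta$ from Lemma 3.2. Put $m=n+2R+1$, and let $n$ be so large that $(n/m)^d>1-\delta$. Denote the probability in the statement by $\pi_n$, and assume that $\pi_n>0$.

The boxes $mz+\{-R,\dots,n+R\}^d$, $z\in\mathbb Z^d$, partition $\mathbb Z^d$. Let $\widetilde{\mathbb Q}$ be the law under which the restrictions of $\omega$ to these boxes are independent, each distributed as under $\mathbb P$ conditioned on $mz+[0,n]^d$ being good. Set
$$\mathbb Q=m^{-d}\sum_{z\in\{0,\dots,m-1\}^d}\widetilde{\mathbb Q}\circ\tau_z^{-1}.$$
This measure is shift-invariant. It is ergodic, because an invariant event has the same probability under $\mathbb Q$ as under $\widetilde{\mathbb Q}$, and the latter is $0$ or $1$.

A lattice box of side $N$ meets at most $(N/m+2)^d$ blocks, each of relative entropy $\log(1/\pi_n)$. Convexity of relative entropy therefore gives
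$$h(\mathbb Q)\le m^{-d}\log(1/\pi_n).$$
Since $\widetilde{\mathbb Q}\ll\mathbb Q$, there is an $\omega$ that homogenizes to $\overline F_{\mathbb Q}$ and for which all the cubes $mz+[0,n]^d$ are good. Lemma 3.2 gives $|\overline F_{\mathbb Q}(M)-s|\le\eta$. Thus $h(\mathbb Q)\ge b$, and $\pi_n\le e^{-bm^d}\le e^{-bn^d}$. ∎

### 3.2. Proof of Proposition 3.1

If $u\notin\mathcal S$, the event is empty for small $r$, since $\mathcal S$ is closed. So let $u\in\mathcal S$, and write
$$I_u(x)=I\big(D^2u(x),f(x)\big).$$
Fix $\sigma>0$ and set $b=\min(I_u,1/\sigma)-\sigma$.

Let $x$ be a Lebesgue point of $b$ at which $u$ is twice differentiable. Put $M=D^2u(x)$ and $s=f(x)$, and take $\delta$ from Lemma 3.3 for the number $b(x)<I(M,s)$. The Taylor polynomial of $u$ at $x$ is $q_M+a$, with $a$ affine. Every sufficiently small closed, axis-parallel cube $\square$ centered at $x$, of side $\ell$, lies in $U$ and satisfies
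$$\max_\square|u-q_M-a|\le\frac{\delta\ell^2}{16},\qquad\max_\square|f-s|\le\delta,\qquad\int_\square b\le(b(x)+\sigma)|\square|.\tag{3.1}$$
By Vitali's covering theorem, there are finitely many disjoint cubes $\square_i$ of this kind, with associated data $x_i,\ell_i,M_i,s_i,\delta_i$, such that $\sum_i\int_{\square_i}b\ge\int_Ub-\sigma$.

Let $r=\min_i\delta_i\ell_i^2/16$. Choose lattice cubes $\square_i^\varepsilon\subset\varepsilon^{-1}\square_i$ of side $n_i=\lfloor\ell_i/\varepsilon\rfloor-1$. We claim that, for small $\varepsilon$, the event $\|u^\varepsilon-u\|_\infty<r$ forces every $\square_i^\varepsilon$ to be $(M_i,s_i,\delta_i)$-good.

To see this, drop the index $i$ and set $w(y)=\varepsilon^{-2}(u^\varepsilon-a)(\varepsilon y)$. By (3.1), in $\square^\varepsilon$ we have
$$|w-q_M|\le\frac{\delta n^2}4,\qquad s-\delta\le F(D^2w,y,\omega)\le s+\delta.$$
Let $y^*$ be the center of $\square^\varepsilon$. By (F1), the two functions
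$$w\pm\Big[\frac{\delta n^2}4+\frac\delta2\Big(\frac{n^2}4-(y_1-y_1^*)^2\Big)\Big]$$
are a supersolution and a subsolution of the Dirichlet problem defining $w_{\square^\varepsilon}$. Hence $|w_{\square^\varepsilon}-q_M|\le\frac58\delta n^2$, which proves the claim.

The cubes $\square_i$ are at positive distance from one another, so the events that the $\square_i^\varepsilon$ are good are independent for small $\varepsilon$. Lemma 3.3 and (3.1) now give
$$\limsup_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P\big(\|u^\varepsilon-u\|_\infty<r\big)\le-\sum_ib(x_i)|\square_i|\le-\int_Ub+\sigma(1+|U|).$$
As $\sigma\downarrow0$, the right-hand side tends to $-J(u)$ by monotone convergence. ∎

## 4. Approximation by mixtures of homogenized operators

We first normalize the homogenized operators so that they average linearly when the media are stacked in layers. Let $E=e_1\otimes e_1$. For $\mathbb Q\in\mathcal E$, let $\widehat F_{\mathbb Q}(M,s)$ be the unique real number $t$ such that
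$$\overline F_{\mathbb Q}(M-tE)=s.$$
Then
$$\widehat F_{\mathbb Q}(M+tE,s)=\widehat F_{\mathbb Q}(M,s)+t,\qquad t\in\mathbb R,\tag{4.1}$$
and, by (F1),
$$\widehat F_{\mathbb Q}(M,s)\ \text{ lies between }\ \Lambda^{-1}\big(\overline F_{\mathbb Q}(M)-s\big)\ \text{ and }\ \overline F_{\mathbb Q}(M)-s.\tag{4.2}$$
Take $t=\widehat F_{\mathbb Q}(M,s)$ and apply (4.2) at $(M-tE+N,s)$ and at $(M-tE,s')$. Together with (4.1), this gives
$$\Lambda^{-1}\operatorname{tr}N\le\widehat F_{\mathbb Q}(M+N,s)-\widehat F_{\mathbb Q}(M,s)\le\Lambda\operatorname{tr}N\qquad(N\ge0),$$
and shows that $\widehat F_{\mathbb Q}$ is $1$-Lipschitz in $s$. By (2.2) and (F2), we also have $|\widehat F_{\mathbb Q}(0,f(x))|\le K$.

A *mixture* consists of finitely many $\mathbb Q_j\in\mathcal E$ with $h(\mathbb Q_j)<\infty$, and Lipschitz functions $\theta_j:\overline U\to[0,1]$ with sum $1$. Its *operator* and its *cost density* are
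$$H(M,x)=\sum_j\theta_j(x)\,\widehat F_{\mathbb Q_j}(M,f(x)),\qquad c(x)=\sum_j\theta_j(x)\,h(\mathbb Q_j).$$
The operator $H$ is admissible, and $|H(0,x)|\le K$. Hence the equation $H(D^2v,x)=0$ has a unique solution in $U$ with boundary values $g$, and this solution belongs to $\mathcal S$. We call it the *solution of the mixture*.

**Proposition 4.1 (Approximation at nearly optimal cost).** *Let $J(u)<\infty$ and $\eta>0$. There is a mixture whose solution $v$ and cost density $c$ satisfy*
$$\|v-u\|_\infty\le3\eta,\qquad\int_Uc\le J(u)+2\eta.$$

### 4.1. One-sided approximations

Recall that $I_u=I(D^2u,f)$. This function is integrable when $J(u)<\infty$.

**Lemma 4.2.** *Let $J(u)<\infty$, let $U'\Subset U$ be open, and let $\eta>0$. There are two mixtures, with operators $H^\pm$ and cost densities $c^\pm$, such that the following hold for each choice of sign.*

1. *We have $\int_U(c^\pm-I_u)_+\le\eta$.*
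2. *If $v\in\mathcal S$ solves $H^\pm(D^2v,x)=0$ in a nonempty open set $V\subset U'$, then*
$$\max_{\overline V}\big[\pm(u-v)\big]\le\max_{\partial V}\big[\pm(u-v)\big]+\eta.$$

*Proof.* By symmetry, it suffices to construct $H^+$. Let $\sigma>0$. By Lemma 2.2, we can fix $\delta$ so small that, with $T=T_\delta$,
$$\|u^{[\delta]}-u\|_{L^\infty(U)}\le\sigma,\qquad\|f\circ T-f\|_{L^\infty(U')}\le\sigma,\qquad\|I_u\circ T-I_u\|_{L^1(U')}\le\sigma.\tag{4.3}$$
Set $L=K+d\Lambda/\delta$.

*Step 1: choosing a medium at each point.* The pairs $(\overline F_{\mathbb Q},h(\mathbb Q))$ with $\mathbb Q\in\mathcal E$ and $h(\mathbb Q)<\infty$ form a subset of $C(\mathbb S^d)\times\mathbb R$. With locally uniform convergence on the first factor, this is a separable metrizable space. Choose $\mathbb Q_0=\mathbb P,\mathbb Q_1,\mathbb Q_2,\dots$ whose pairs are dense in this subset.

For almost every $x\in U'$, the function $u$ is twice differentiable at $y=T(x)$, and $I_u(y)<\infty$. By (1.3) and density, some index $j$ then satisfies
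$$|\overline F_{\mathbb Q_j}(D^2u(y))-f(y)|<\sigma,\qquad h(\mathbb Q_j)<I_u(y)+\sigma.\tag{4.4}$$
Let $j(x)$ be the least such index. It is a measurable function of $x$. Lemma 2.2(2) and (4.3) give
$$\overline F_{\mathbb Q_{j(x)}}\big(D^2u^{[\delta]}(x)\big)\ge f(x)-2\sigma.$$
We also have $D^2u^{[\delta]}\ge-\mathrm{Id}/\delta$. Using (4.2), we obtain for almost every $x\in U'$
$$\widehat F_{\mathbb Q_j}\big(D^2u^{[\delta]}(x),f(x)\big)\ge\begin{cases}-2\sigma&\text{for }j=j(x),\\-L&\text{for every }j.\end{cases}\tag{4.5}$$

*Step 2: smoothing the choice.* For $m\in\mathbb N$, define $j_m(x)=j(x)$ if $x\in U'$ and $j(x)\le m$, and $j_m(x)=0$ at all other points of $\mathbb R^d$. For $0\le j\le m$, let $\theta_j$ be the convolution of $\mathbf 1_{\{j_m=j\}}$ with a standard mollifier of radius $r$. Put $\theta_j=0$ for $j>m$. This defines a mixture, with operator $H^+$ and cost density $c^+$. By (4.5),
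$$H^+\big(D^2u^{[\delta]}(x),x\big)\ge-e(x),\qquad e(x):=2\sigma+L\big(1-\theta_{j(x)}(x)\big),\tag{4.6}$$
for almost every $x\in U'$.

As $r\downarrow0$ with $m$ fixed, $\theta_{j(x)}(x)\to1$ almost everywhere on $\{j\le m\}$, and $c^+\to h(\mathbb Q_{j_m})$ in $L^1(U)$. Choose first $m$ large and then $r$ small, so that
$$\|e\|_{L^d(U')}\le2\sigma|U|^{1/d}+\sigma,\qquad\|c^+-h(\mathbb Q_{j_m})\|_{L^1(U)}\le\sigma.$$
This is possible because $L$ was fixed before $m$ and $r$.

Since $h(\mathbb Q_0)=0$, inequality (4.4) gives $h(\mathbb Q_{j_m})\le(I_u\circ T+\sigma)\mathbf 1_{U'}$ almost everywhere. Hence, by (4.3),
$$\int_U(c^+-I_u)_+\le(2+|U|)\sigma.\tag{4.7}$$

*Step 3: comparison.* Let $v$ and $V$ be as in 2, and let $X$ be a super-Hessian of $u^{[\delta]}-v$ at $x\in V$. Since $u^{[\delta]}+|\cdot|^2/(2\delta)$ is convex, $X+\mathrm{Id}/\delta$ is a super-Hessian of $-v$ at $x$. As $v\in\mathcal S$, this gives $\mathcal P^+(X)\ge-L$, whatever the point $x$.

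At almost every $x\in V$, both $u^{[\delta]}$ and $v$ are twice differentiable and (4.6) holds. At those points,
$$\mathcal P^+(X)\ge H^+\big(D^2u^{[\delta]}(x),x\big)-H^+\big(D^2v(x),x\big)\ge-e(x).$$
We can therefore apply Lemma 2.1 to $u^{[\delta]}-v$, after redefining $e$ to be $L$ on a null set. Together with (4.3), it yields
$$\max_{\overline V}(u-v)\le\max_{\partial V}(u-v)+C\sigma,\tag{4.8}$$
where $C$ depends only on $d$, $\Lambda$ and $U$. Taking $\sigma$ small in (4.7) and (4.8) proves the lemma. ∎

### 4.2. Proof of Proposition 4.1

We use $H^+$ where the solution is too low and $H^-$ where it is too high. Steering equations with regular coefficients towards a prescribed solution is in the spirit of Jensen [Je] and Jensen, Kocan and Święch [JKS]. Here the equations must in addition be mixtures, and their cost must be controlled.

The functions $u-v$, $v\in\mathcal S$, are equicontinuous and vanish on $\partial U$. Hence there is an open set $U'\Subset U$ such that $|u-v|\le\eta$ outside $U'$ for all $v\in\mathcal S$. There are also a Lipschitz partition of unity $\chi_1,\dots,\chi_n$ on $\overline U$ and points $x_1,\dots,x_n\in\overline U$ such that
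$$|(u-v)(x)-(u-v)(x_i)|\le\eta\qquad\text{whenever }v\in\mathcal S\text{ and }\chi_i(x)>0.\tag{4.9}$$
Take $H^\pm$ and $c^\pm$ from Lemma 4.2, for this $U'$ and $\eta$.

For $t\in[0,1]^n$, put $\vartheta_t=\sum_it_i\chi_i$. Then
$$H_t=\vartheta_tH^++(1-\vartheta_t)H^-$$
is the operator of a mixture, with cost density $c_t=\vartheta_tc^++(1-\vartheta_t)c^-$. For every $t$,
$$\int_Uc_t\le\int_U\big[I_u+(c^+-I_u)_++(c^--I_u)_+\big]\le J(u)+2\eta.$$
Let $v_t\in\mathcal S$ be the solution of this mixture. By (V1) and (V2), the map $t\mapsto v_t$ is continuous.

Let $\psi:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-\eta]$ and to $1$ on $[\eta,\infty)$. By Brouwer's theorem, there is $t\in[0,1]^n$ such that
$$t_i=\psi\big((u-v_t)(x_i)\big),\qquad1\le i\le n.$$
Suppose that the open set $V=\{u-v_t>2\eta\}\subset U'$ is nonempty. If $x\in V$ and $\chi_i(x)>0$, then $t_i=1$ by (4.9). Thus $H_t=H^+$ on $V$. Since $u-v_t=2\eta$ on $\partial V$, Lemma 4.2 gives $u-v_t\le3\eta$ on $V$. So in all cases $u-v_t\le3\eta$ on $\overline U$.

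Likewise, $H_t=H^-$ on $\{v_t-u>2\eta\}$, which gives $v_t-u\le3\eta$. ∎

## 5. Proof of Theorem 1.2

It remains to prove the following counterpart of Proposition 3.1.

**Proposition 5.1 (Local lower bound).** *For every $u\in C(\overline U)$ and $r>0$,*
$$\liminf_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P\big(\|u^\varepsilon-u\|_\infty<r\big)\ge-J(u).$$

### 5.1. Layered media

Fix a mixture $(\mathbb Q_j,\theta_j)_{1\le j\le m}$, with operator $H$, cost density $c$ and solution $v$. Put $\Theta_0=0$ and $\Theta_j=\theta_1+\dots+\theta_j$. In this subsection, $x_1$ is the first coordinate of $x$, and $\{t\}$ is the fractional part of $t$.

For $\rho>0$, consider the cubes $\square=\rho(z+[0,1]^d)$, $z\in\mathbb Z^d$, that are contained in $U$. Let $x_\square$ be the center of such a cube. Its *slab of type $j$* is the open rectangle, possibly empty,
$$\big\{x\in\operatorname{int}\square:\ \Theta_{j-1}(x_\square)<\{x_1/\rho\}<\Theta_j(x_\square)\big\}.$$
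Writing $j(S)$ for the type of a slab $S$, we have
$$\sum_S|S|\,h(\mathbb Q_{j(S)})=\sum_\square\rho^dc(x_\square)\longrightarrow\int_Uc\qquad\text{as }\rho\downarrow0.\tag{5.1}$$
Let $\mathcal S_\rho$ be the set of $w\in\mathcal S$ that solve $\overline F_{\mathbb Q_{j(S)}}(D^2w)=f$ in every slab $S$. We do not need to know whether $\mathcal S_\rho$ has only one element.

**Lemma 5.2.** *If $\rho\to0$ along a sequence and $w_\rho\in\mathcal S_\rho$, then $w_\rho\to v$ uniformly.*

*Proof.* By compactness and uniqueness, it suffices to show that any uniform limit $w$ of the $w_\rho$ solves $H(D^2w,x)=0$. By symmetry, we only check that $w$ is a subsolution. We use Evans's perturbed test function method [Ev].

Suppose that $H(M,x^*)<0$ for a super-Hessian $M$ of $w$ at $x^*\in U$. Choose $\gamma>0$ so small that $N=M+4\gamma\,\mathrm{Id}$ satisfies $\beta:=-H(N,x^*)>0$. Write $B_r$ for the open ball of radius $r$ centered at $x^*$. There is a quadratic polynomial $\phi$ with Hessian $N$ such that, for all small $r$,
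$$\phi(x^*)=w(x^*),\qquad w-\phi\le-\gamma r^2\ \text{ on }\partial B_r.\tag{5.2}$$

Set $a_j=\widehat F_{\mathbb Q_j}(N,f(x^*))+\beta$, so that $\sum_j\theta_j(x^*)a_j=0$. By (4.1),
$$\widehat F_{\mathbb Q_j}\big(N-a_jE,f(x^*)\big)=-\beta.$$
By (4.2) and the continuity of $f$, for small $r$ we have $B_{2r}\subset U$ and
$$\overline F_{\mathbb Q_j}(N-a_jE)<f\quad\text{in }B_r,\qquad1\le j\le m.\tag{5.3}$$

Let $A_j=(\Theta_{j-1}(x^*),\Theta_j(x^*))$. Since $\sum_j|A_j|a_j=0$, there is a $1$-periodic function $\chi\in C^{1,1}(\mathbb R)$ with $\chi''=-a_j$ on $A_j$. Define
$$\phi_\rho(x)=\phi(x)+\rho^2\chi(x_1/\rho).$$
Call $x\in B_r$ *matched* if, for some $j$, it lies in a slab of type $j$ and $\{x_1/\rho\}\in A_j$. For small $\rho$, every grid cube that meets $B_r$ lies in $B_{2r}$ and satisfies $|\Theta_j(x_\square)-\Theta_j(x^*)|\le Cr$ for all $j$. The unmatched points therefore have measure at most $Cr^{d+1}$. Here and below, $C$ does not depend on $r$ or $\rho$.

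Let $X$ be a super-Hessian of $w_\rho-\phi_\rho$ at $x\in B_r$. If $x$ is matched with type $j$, then $D^2\phi_\rho=N-a_jE$ near $x$, so
$$\overline F_{\mathbb Q_j}(X+N-a_jE)\ge f(x).$$
Together with (5.3), this gives $\mathcal P^+(X)\ge0$. At an arbitrary $x$, the uniform $C^{1,1}$ bound on $\phi_\rho$ shows that $X+C\,\mathrm{Id}$ is a super-Hessian of $w_\rho\in\mathcal S$. Hence $\mathcal P^+(X)\ge-K-d\Lambda C$.

Lemma 2.1 now yields
$$(w_\rho-\phi_\rho)(x^*)\le\max_{\partial B_r}(w_\rho-\phi_\rho)+Cr^{2+1/d}.$$
Letting $\rho\to0$ and using (5.2), we obtain $0\le-\gamma r^2+Cr^{2+1/d}$. This is false for small $r$. ∎

### 5.2. The change of measure

*Proof of Proposition 5.1.* We may assume that $J(u)<\infty$. Let $0<\eta<r/4$, and take the mixture given by Proposition 4.1. By Lemma 5.2 and (5.1), we can fix $\rho$ such that
$$\|w-u\|_\infty\le4\eta\ \text{ for all }w\in\mathcal S_\rho,\qquad\sum_S|S|\,h(\mathbb Q_{j(S)})\le J(u)+3\eta.\tag{5.4}$$

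Take independent environments $\omega^0$, of law $\mathbb P$, and $\omega^S$, of law $\mathbb Q_{j(S)}$, one for each slab. Define
$$\omega^\varepsilon_z=\begin{cases}\omega^S_z&\text{if }\varepsilon z\in S,\\\omega^0_z&\text{if }\varepsilon z\text{ lies in no slab,}\end{cases}$$
and let $\mathbb Q^\varepsilon$ be the law of $\omega^\varepsilon$. The sets $\Delta_S=\mathbb Z^d\cap\varepsilon^{-1}S$ are disjoint rectangular boxes. By independence, (2.3) and (5.4),
$$\limsup_{\varepsilon\downarrow0}\varepsilon^d\operatorname{Ent}(\mathbb Q^\varepsilon)=\limsup_{\varepsilon\downarrow0}\varepsilon^d\sum_S\operatorname{Ent}_{\Delta_S}(\mathbb Q_{j(S)})\le J(u)+3\eta.\tag{5.5}$$

Almost surely, each $\omega^S$ homogenizes to $\overline F_{\mathbb Q_{j(S)}}$. On any compact subset of $S$, (F3) gives $F(\cdot,x/\varepsilon,\omega^\varepsilon)=F(\cdot,x/\varepsilon,\omega^S)$ for small $\varepsilon$. So, almost surely, every limit point as $\varepsilon\downarrow0$ of the solutions $u^\varepsilon(\cdot,\omega^\varepsilon)$ belongs to $\mathcal S_\rho$. Since $\mathcal S$ is compact and $4\eta<r$, (5.4) gives
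$$\mathbb Q^\varepsilon\big(\|u^\varepsilon-u\|_\infty<r\big)\longrightarrow1.$$
By (2.4) and (5.5),
$$\liminf_{\varepsilon\downarrow0}\varepsilon^d\log\mathbb P\big(\|u^\varepsilon-u\|_\infty<r\big)\ge-J(u)-3\eta.$$
We conclude by letting $\eta\downarrow0$. ∎

*Proof of Theorem 1.2.* The lower bound for open sets follows from Proposition 5.1. If $A$ is closed, then $A\cap\mathcal S$ is compact. Covering it by finitely many balls supplied by Proposition 3.1 gives the upper bound.

Finally, suppose that $u_n\to u$. Every ball centered at $u$ contains a ball centered at $u_n$ for large $n$. Propositions 3.1 and 5.1 then give $J(u)\le\liminf_nJ(u_n)$. Thus the level sets of $J$ are closed subsets of $\mathcal S$, and they are compact. ∎

## 6. Consequences of the LDP

Both applications below rely on the continuity of the homogenized operator with respect to the law of the medium.

**Lemma 6.1.** *Let $\mathbb Q_i,\mathbb Q\in\mathcal E$. If the marginals of $\mathbb Q_i$ on every finite box converge in total variation to those of $\mathbb Q$, then $\overline F_{\mathbb Q_i}(M)\to\overline F_{\mathbb Q}(M)$ for every $M$.*

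*Proof.* Put $s=\overline F_{\mathbb Q}(M)$, fix $\eta>0$, and take $\delta$ from Lemma 3.2. By Theorem 2.3, compactness and uniqueness, $n^{-2}w_{[0,n]^d}(n\,\cdot)\to q_M$ uniformly, $\mathbb Q$-almost surely. So we may fix $n$ such that $[0,n]^d$ fails to be $(M,s,\delta)$-good with $\mathbb Q$-probability less than $\delta$. For large $i$, the same holds under $\mathbb Q_i$.

Tile $[-kn,kn]^d$ by lattice cubes of side $n$, and let $p_k$ be the fraction of them that are not good. By stationarity and Fatou's lemma, $\liminf_kp_k<\delta$ with positive $\mathbb Q_i$-probability. Lemma 3.2 then gives $|\overline F_{\mathbb Q_i}(M)-s|\le\eta$. ∎

### 6.1. Proofs of Proposition 1.3 and Corollary 1.4

Taking $\mathbb Q=\mathbb P$ in (1.3) shows that $I(M,\overline F_{\mathbb P}(M))=0$. Conversely, suppose that $I(M,s)=0$. Then there are $\mathbb Q_i\in\mathcal E$ with $h(\mathbb Q_i)\to0$ and $\overline F_{\mathbb Q_i}(M)\to s$. By (2.3) and Pinsker's inequality, Lemma 6.1 applies with limit $\mathbb P$. Hence $s=\overline F_{\mathbb P}(M)$.

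It follows that $J(u)=0$ exactly when $u\in\mathcal S$ and $\overline F_{\mathbb P}(D^2u)=f$ almost everywhere. The function $\bar u$ has these properties. Let $u$ be any function that has them, and suppose that it is not a viscosity subsolution. Then $u-\phi$ has a strict local maximum at some $x^*$, for a quadratic polynomial $\phi$ with $\overline F_{\mathbb P}(D^2\phi)<f(x^*)$. In a small ball around $x^*$, the function $u-\phi$ satisfies the hypothesis of Lemma 2.1 with $e=0$ almost everywhere and $e=K+d\Lambda|D^2\phi|$ on the exceptional set. This contradicts the strict maximum. By symmetry $u$ is also a supersolution, so $u=\bar u$. This proves Proposition 1.3.

A good rate function attains its infimum on every nonempty closed set. Hence $\kappa(t)>0$. Theorem 1.2 shows that the lower and upper limits of
$$\varepsilon^d\log\mathbb P\big(\|u^\varepsilon-\bar u\|_\infty\ge t\big)$$
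lie between $-\kappa(t+)$ and $-\kappa(t)$, which gives the stated limit. The assertion about $u^\varepsilon(x)$ follows from the contraction principle [DZ, Theorem 4.2.1] and Proposition 1.3. ∎

### 6.2. Proof of Theorem 1.5

Every $u^\varepsilon$ satisfies (1.6) and the boundary condition. These conditions define a closed subset of $C(\overline U)$, so $J$ is infinite outside it by Proposition 5.1.

Conversely, suppose that $F_{\min}(M)\le s\le F_{\max}(M)$, and choose $a,b\in\mathcal X$ with $F_a(M)\le s\le F_b(M)$. For $p\in[0,1]$, let $\mathbb Q_p$ be the product measure with marginal $(1-p)\delta_a+p\delta_b$. Then $h(\mathbb Q_p)\le\log(1/\mu_*)$.

By Lemma 6.1, the function $p\mapsto\overline F_{\mathbb Q_p}(M)$ is continuous. It equals $F_a(M)$ at $p=0$ and $F_b(M)$ at $p=1$, so it takes the value $s$. Thus
$$I(M,s)\le\log(1/\mu_*).$$
A function $u$ that satisfies (1.6) and the boundary condition belongs to $\mathcal S$, and it satisfies (1.6) pointwise almost everywhere. Therefore $J(u)\le|U|\log(1/\mu_*)$.

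Applying this to $u_{\min}$ and $u_{\max}$ gives the finiteness of $\kappa(t)$ in the stated range. Its positivity is part of Corollary 1.4. ∎
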